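\documentclass[a4paper, 11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\diff}{\mathop{}\!d}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\lipnorm}[1]{\norm{#1}_{\mathrm{Lip}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\supp}{supp}
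\DeclareMathOperator{\dist}{dist}

\title[A Strict Hierarchy of Multiple Mixing Rates]
{A Strict Hierarchy of Multiple Mixing Rates for Volume-preserving
Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  Let $k \geq 2$ and $r \geq 1$ be integers. We construct a $C^r$
  diffeomorphism $T$ of a compact manifold, preserving a smooth volume
  $\mu$, whose $k$-fold correlations decay exponentially for Lipschitz
  continuous observables, and smooth functions such that
  \[
    \int \prod_{i=0}^{k} \varphi_i \circ T^{in} \diff\mu
    - \prod_{i=0}^{k} \int \varphi_i \diff\mu \geq n^{-13}
  \]
  for infinitely many $n$. Thus, even for volume, exponential mixing of
  one order does not force superpolynomial mixing of the next. In
  particular, the $3$-fold mixing hypothesis in Borel--Cantelli lemmas
  for recurrence does not follow from $2$-fold mixing, and a question
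  of Dolgopyat, Kanigowski and Rodriguez Hertz has a negative answer
  for smooth measures in every finite smoothness class.
\end{abstract}

\maketitle

\section{Introduction}
Rokhlin \cite{Rokhlin} asked in 1949 whether a mixing transformation
must be mixing of all orders, and a positive answer has recently been
announced in \cite{OpenAI}. Most uses of higher order mixing in smooth
dynamics, however, require a rate. Quantitative recurrence is a typical
case. To count the times at which the orbit of $x$ enters a small ball
around $x$, one estimates the measure of the set of points that return
both at time $n$ and at time $m$. This involves three points, $x$,
$T^nx$ and $T^mx$. Accordingly, the strong Borel--Cantelli lemmas for
recurrence of Rodriguez Sponheimer \cite{RS} and of Persson and
Rodriguez Sponheimer \cite{PRS} assume that $3$-fold correlations decay
exponentially. Exponential mixing of all orders is likewise the
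hypothesis of the central limit theorem of Bj\"orklund and Gorodnik
\cite{BG} and of the laws for close returns of Dolgopyat, Fayad and Liu
\cite{DFL}.

For some systems only the $2$-fold estimate is available; Lozi maps are
given as an example in \cite[\S6.2]{RS}. One would therefore like to
know whether the higher estimates come for free. Dolgopyat, Kanigowski
and Rodriguez Hertz \cite{DKR} proved that a $C^{1+\alpha}$
diffeomorphism of a compact manifold that is exponentially mixing for a
smooth measure is Bernoulli, and hence mixing of all orders. Their
proof gives no rate, and they asked \cite[Question~1.7]{DKR} whether
exponential mixing implies exponential mixing of all orders. The
question is recorded as open by Auer and Liu \cite{AL}.

We show that for smooth measures the implication fails at every order,
and that the next order need not even decay faster than a fixed power.
The main result is Theorem~\ref{thm:general}, which has the following
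consequence.

\begin{theorem}\label{thm:main}
  There is a compact $10$-dimensional manifold $M$ with a smooth volume
  $\mu$ of mass one and the following property. For all integers
  $k \geq 2$ and $r \geq 1$ there is a $C^r$ diffeomorphism
  $T \colon M \to M$ that preserves $\mu$, is Bernoulli, and whose
  $k$-fold correlations decay exponentially for Lipschitz continuous
  observables, while
  \[
    \int \prod_{i=0}^{k} \varphi_i \circ T^{in} \diff\mu
    - \prod_{i=0}^{k} \int \varphi_i \diff\mu \geq n^{-13}
  \]
  for some $\varphi_0,\dotsc,\varphi_k \in C^\infty(M)$ and infinitely
  many $n$.
\end{theorem}

Since the measure must be volume, we are not free to design a
stochastic process and code it into a horseshoe. The dependence has to
be produced by the map. We use a skew product over a hyperbolic toral
automorphism whose fibre $Y$ is a compact quotient of
$G = \SL_2(\reals) \times \SL_2(\reals)$. Along most orbits the cocycle
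escapes to infinity in $G$ at linear speed, which makes the fibre mix.
With polynomially small probability it instead makes a long loop, at
the end of which the fibre has been moved by an element $g \in G$ of
moderate size. This element is determined by the sum of $k-1$ angles,
read from the base at $k-1$ intermediate times. Its law is chosen so
that $gy$ is uniformly distributed in $Y$ for every $y$. The return of
the fibre can then be detected with $k+1$ observations, but not with
$k$.

Several ingredients have antecedents. Hiding a dependence in a sum of
independent variables is the classical way to separate pairwise from
mutual independence, and underlies Ledrappier's example
\cite{Ledrappier}. Skew products with homogeneous fibres are studied in
\cite{DDKN, DKR}. We steer the cocycle by exchanging expanding and
contracting directions, which is the mechanism of Ma\~n\'e and Bochi
\cite{Bochi}. Bocker-Neto and Viana \cite{BV} made such exchanges small
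in a H\"older norm by letting the fibre expand faster than the base,
and Wang and You \cite{WY} tuned near-exchanges inductively over
rotations. The closest construction that we know is the continuous
cocycle without exponential large deviations of Gou\"ezel and Stoyanov
\cite{GS}. The spectral property that we need of $Y$ comes from the
positivity method of Stark and Odlyzko \cite{Odlyzko}, which Miller
\cite{Miller} applied to Laplace eigenvalues.

\subsection*{Paper Structure}
Section~\ref{sec:results} describes the skew products and states
Theorem~\ref{thm:general}, with a corollary on large deviations of
Lyapunov exponents. In Section~\ref{sec:lemmas}, we find the law of $g$
and select the orbit segments on which the cocycle will be modified.
The cocycle is built and estimated in Section~\ref{sec:props}. The
correlations are computed in Section~\ref{sec:proof}, and
Section~\ref{sec:final} discusses the scope of the result.

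\section{Results}\label{sec:results}
\subsection{Setting and Notation}
We write $\lipnorm{\varphi}$ for the sum of the supremum norm and the
Lipschitz constant of $\varphi$.

\begin{definition}[$k$-fold Decay of Correlations]
  Let $T$ preserve a probability measure $\mu$ on a compact metric
  space. Its \emph{$k$-fold correlations decay exponentially} if there
  are $C_0,\tau > 0$ such that
  \[
    \Bigl| \int \prod_{i=1}^{k} \varphi_i \circ T^{t_i} \diff\mu
    - \prod_{i=1}^{k} \int \varphi_i \diff\mu \Bigr|
    \leq C_0 e^{-\tau \min_i (t_{i+1}-t_i)}
    \prod_{i=1}^{k} \lipnorm{\varphi_i}
  \]
  for all Lipschitz continuous $\varphi_i$ and all integers
  $0 \leq t_1 < \dotsb < t_k$.
\end{definition}

Equip $G = \SL_2(\reals) \times \SL_2(\reals)$ with a right-invariant
Riemannian metric, and let $\norm{g}$ be the larger of the operator
norms of the two components of $g$. Matrix formulas in $G$ are read in
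each component separately. We put
$a(\ell) = \operatorname{diag}(e^{\ell},e^{-\ell})$ and
\[
  u^+(p) = \begin{pmatrix} 1 & p \\ 0 & 1 \end{pmatrix}, \quad
  u^-(p) = \begin{pmatrix} 1 & 0 \\ p & 1 \end{pmatrix}, \quad
  R_\theta = \begin{pmatrix} \cos\theta & \sin\theta \\
  -\sin\theta & \cos\theta \end{pmatrix}.
\]

Let $\mathcal{D}$ be the quaternion algebra over $\mathbb{Q}(\sqrt5)$
ramified exactly at the primes $(2)$ and $(\sqrt5)$, whose norms are
$4$ and $5$, and let $\ocal$ be a maximal order. The two real places
embed the group $\ocal^1$ of units of reduced norm one in $G$. Let
$\Gamma$ be generated by $\ocal^1$ and the centre of $G$. This is an
irreducible cocompact lattice, so $Y = G/\Gamma$ is a compact
$6$-dimensional manifold with a $G$-invariant smooth probability
measure $\diff y$.

\begin{theorem}[Bj\"orklund--Einsiedler--Gorodnik]\label{thm:beg}
  For each $q \geq 2$ there are $C,c > 0$ such that, for all
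  $g_1,\dotsc,g_q \in G$ and all Lipschitz continuous
  $\varphi_1,\dotsc,\varphi_q$ on $Y$,
  \[
    \Bigl| \int \prod_{i} \varphi_i(g_iy) \diff y
    - \prod_{i} \int \varphi_i \diff y \Bigr|
    \leq C \Bigl( \min_{i \neq i'} \norm{g_i g_{i'}^{-1}} \Bigr)^{-c}
    \prod_{i} \lipnorm{\varphi_i}.
  \]
\end{theorem}

This is \cite[Theorem~1.1]{BEG}, with Sobolev norms replaced by
Lipschitz norms through mollification. Its hypothesis, a strong
spectral gap, holds for $Y$ by Kelmer and Sarnak \cite{KS}.

Let $f$ be the automorphism of $\torus^2$ with matrix
$\bigl(\begin{smallmatrix} 2&1\\1&1 \end{smallmatrix}\bigr)$, and let
$\prob$ denote the Lebesgue measure on any torus. Given a positive
integer $\kappa$, let $S = f \times f^\kappa$. The orbit of
$z = (x,\xi) \in \torus^4$ is written $z_t = (x_t,\xi_t) = S^tz$, and
$\xi^{(1)} \in \torus$ is the first coordinate of $\xi$. A $C^r$ map
$B \colon \torus^4 \to G$ defines a $C^r$ diffeomorphism
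\begin{equation}\label{eq:skew}
  T(z,y) = (Sz, B(z)y)
\end{equation}
of $M = \torus^4 \times Y$ that preserves
$\diff\mu = \diff z \diff y$. For integers $s < t$ we write
\[
  B(s,t) = B(z_{t-1}) \dotsm B(z_s),
\]
and call this the product over $(s,t)$.

The integers $k \geq 2$ and $r \geq 1$ are fixed from now on. The
construction has four parameters, chosen in the following order: a
large integer $A$ depending only on $r$, a small $\eps > 0$, a large
multiple $K$ of $k$, and a large $\Lambda$ such that $\eps\Lambda$ is
an integer. Each of the last three is taken sufficiently small or large
in terms of $k$, $r$ and the earlier parameters. We set
\[
  \kappa = \eps\Lambda, \qquad \delta = \eps^{3k^2}, \qquad
  n_j = K^j, \qquad L_j = \Lambda n_j.
\]
The positive constants $C$ and $c$, and those implied by $O(\cdot)$,
depend only on $k$ and $r$. The positive constant $\tau$ may depend on
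all the parameters. All of them may change from line to line.

\subsection{Main Result}

\begin{theorem}\label{thm:general}
  There are $\kappa$ and a $C^r$ map $B \colon \torus^4 \to G$ for
  which the diffeomorphism \eqref{eq:skew} has the following
  properties.
  \begin{enumerate}
    \item[(i)] Its $k$-fold correlations decay exponentially.
    \item[(ii)] There are $\varphi_0,\dotsc,\varphi_k \in C^\infty(M)$
      with $\int \varphi_0 \diff\mu = 0$ such that
      \[
        \int \prod_{i=0}^{k} \varphi_i \circ T^{in} \diff\mu
        \geq n^{-13}
      \]
      for infinitely many $n$.
  \end{enumerate}
\end{theorem}

\begin{remark}
  By mollification, (i) extends to H\"older continuous observables.
  Since the functions in (ii) are $C^\infty$, the result does not
  depend on which of the usual classes of observables is used to define
  exponential mixing.
\end{remark}

\subsection{Large Deviations Corollary}
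Gou\"ezel and Stoyanov \cite[Theorem~A.3]{GS} constructed a continuous
$\SL_2(\reals)$-cocycle over a shift whose top Lyapunov exponent does
not have exponential large deviations. They expected the same to be
possible for H\"older cocycles with small exponent. The first component
of $B$ shows that it is possible in every finite smoothness class.

\begin{corollary}\label{cor:ld}
  For each $r$ there is a $C^r$ cocycle
  $B' \colon \torus^4 \to \SL_2(\reals)$ over a hyperbolic toral
  automorphism that has positive Lyapunov exponent with respect to
  $\prob$ and satisfies
  \[
    \prob\bigl( \norm{B'(0,n)} \leq 2 \bigr) \geq n^{-13}
  \]
  for infinitely many $n$.
\end{corollary}

\section{Properties of \texorpdfstring{$Y$}{Y} and
\texorpdfstring{$f$}{f}}\label{sec:lemmas}
Lemmas~\ref{lem:eigen}--\ref{lem:keys} produce a random element of $G$
that sends every point of $Y$ to a uniformly distributed point.
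Lemmas~\ref{lem:decouple}--\ref{lem:density} concern the base. We
identify $\SO(2)^2 \backslash Y$ with
$\Gamma \backslash (\hyp \times \hyp)$, where $\hyp$ is the hyperbolic
plane.

\begin{lemma}\label{lem:eigen}
  If a non-constant function on $\Gamma \backslash (\hyp \times \hyp)$
  is an eigenfunction of both hyperbolic Laplacians, then one of its
  two eigenvalues exceeds $\frac14$.
\end{lemma}

\begin{proof}
  The field $\mathbb{Q}(\sqrt5)$ has narrow class number one, and its
  totally positive units are squares. By strong approximation
  \cite[Chapter~28]{Voight}, functions on
  $\Gamma \backslash (\hyp \times \hyp)$ therefore lift to automorphic
  forms on $\mathcal{D}^\times$ with trivial central character that are
  invariant under the local units of $\ocal$. One-dimensional
  representations give only constants.

  Suppose that the lemma fails. The Jacquet--Langlands correspondence
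  \cite{JL} then gives a cuspidal representation $\Pi$ of
  $\mathrm{GL}_2$ over $\mathbb{Q}(\sqrt5)$ with trivial central
  character and the following local components. At $(2)$ and $(\sqrt5)$
  it is an unramified twist of the Steinberg representation, and at all
  other primes it is unramified. At the real places $i = 1,2$ it has a
  vector of weight zero with eigenvalue $\frac14 - s_i^2$, where
  $0 \leq s_i < \frac12$.

  The Rankin--Selberg function $L(s) = L(s,\Pi \times \tilde\Pi)$ has
  conductor $5^4 \cdot (4 \cdot 5)^2 = 500^2$. With $\Gamma_\reals$ the
  usual real gamma factor, put
  \[
    F(s) = s(s-1)\, 500^{s} L(s) \prod_{i=1}^{2} \Gamma_\reals(s)^2
    \Gamma_\reals(s+2s_i) \Gamma_\reals(s-2s_i).
  \]
  This function is entire of order one, is real on the real axis,
  satisfies $F(s) = F(1-s)$, and has no zeros with real part greater
  than $1$ (see \cite{Jacquet} and \cite[Chapter~5]{IK}). Its Hadamard
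  factorisation gives
  \[
    \frac{F'}{F}\Bigl(\frac32\Bigr)
    = \sum_{F(s) = 0} \operatorname{Re} \frac{1}{3/2 - s} \geq 0.
  \]

  On the other hand, $\log L$ has non-negative Dirichlet coefficients.
  At the two ramified primes this is seen from the Euler factors
  $(1-q^{-s})^{-1}(1-q^{-s-1})^{-1}$ with $q = 4,5$. Hence
  $(L'/L)(\frac32) \leq 0$. The logarithmic derivative of
  $\Gamma_\reals$ is concave on $(0,\infty)$, and its value at
  $\frac32$ is
  $\frac12(\frac\pi2 - \gamma - \log 8\pi) < -1.115$, where $\gamma$ is
  Euler's constant. It follows that
  \[
    \frac{F'}{F}\Bigl(\frac32\Bigr)
    \leq \frac23 + 2 + \log 500 - 8 \cdot 1.115 < 8.882 - 8.920 < 0,
  \]
  a contradiction.
\end{proof}

\begin{lemma}\label{lem:nu}
  There is an $\SO(2)^2$-bi-invariant probability measure $\nu$ on $G$,
  with positive density and $\int \norm{g} \diff\nu < \infty$, such
  that
  \[
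    \int \varphi(gy) \diff\nu(g) = \int_Y \varphi
  \]
  for all continuous $\varphi \colon Y \to \reals$ and all $y \in Y$.
\end{lemma}

\begin{proof}
  Take an orthonormal basis of joint eigenfunctions for the functions
  of mean zero on $\Gamma \backslash (\hyp \times \hyp)$. By
  Lemma~\ref{lem:eigen}, the larger eigenvalue of the $n$th function is
  $\frac14 + t_n^2$ with $t_n > 0$. Weyl's law in dimension four gives
  $\sum t_n^{-6} < \infty$.

  We identify finite $\SO(2)$-bi-invariant measures $\sigma$ on
  $\SL_2(\reals)$ with radial measures on $\hyp$, and write
  $d(g) = 2\log\norm{g}$ for the radial distance. Such a measure acts
  on bounded eigenfunctions of eigenvalue $\frac14 + t^2$ as
  multiplication by its Selberg transform $\hat\sigma(t)$
  \cite[\S1.8]{Iwaniec}. The transform turns convolutions into
  products, and $\hat\sigma(\mathrm{i}/2)$ is the total mass.

  It suffices to find a radial probability measure $\nu_1$ with
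  positive density, $\int e^{d/2} \diff\nu_1 < \infty$, and
  $\hat\nu_1(t_n) = 0$ for all $n$. Indeed, $\nu = \nu_1 \times \nu_1$
  then annihilates our basis. Being left $\SO(2)^2$-invariant, it
  annihilates every function of mean zero in $L^2(Y)$, and continuity
  gives the identity at every $y$.

  For $s > 0$ let $\sigma_s$ be the positive measure with density
  $(8\pi^2(\cosh s - \cosh d))^{-1/2}$ on the disc $\{d < s\}$. This is
  the wave kernel of $\hyp$. It has $\hat\sigma_s(t) = \sin(st)/t$ and
  mass $2\sinh(s/2)$. Thus $\sigma_{\pi/t_n}$ takes care of a single
  $t_n$. To deal with all large $n$ at once, let $0 < h < 1$ and put
  \[
    H_J(t) = e^{-(ht)^6} \prod_{n > J} \bigl( 1 - (t/t_n)^6 \bigr),
    \qquad
    q_J(s) = \frac1\pi \int_\reals t H_J(t) \sin(st) \diff t.
  \]
  The product is at most $\exp(|t|^6 \sum_{n>J} t_n^{-6})$ in modulus.
  So for fixed $h$ and large $J$, the even entire functions $H_J$ are
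  bounded in the strip $|\operatorname{Im} t| \leq 5$ by a fixed
  multiple of $e^{-h^6|t|^6/2}$. Shifting the contour shows that
  $e^{5s}q_J(s)$ is bounded on $(0,\infty)$, uniformly in $J$. By
  Fourier inversion, the signed measure
  $\sigma = \int_0^\infty q_J(s) \sigma_s \diff s$ has transform $H_J$.
  Its mass is $H_J(\mathrm{i}/2) \geq 1$, and
  \[
    \int (e^{2d} - 1) \diff|\sigma|
    \leq \int_0^\infty 2s^2e^{3s} |q_J(s)| \diff s.
  \]
  As $J \to \infty$, $q_J(s)$ tends to $h^{-2}q(s/h)$, where
  $q(s) = O(e^{-5s})$ is independent of $h$. The right-hand side
  therefore has a limit of size $O(h)$. We fix $h$ and $J$ so that it
  is less than $1$.

  Let $\varrho = e^{-2d}$. Since discs of radius $d$ have area
  $O(e^d)$, the function $e^{d/2}\varrho$ is integrable. The triangle
  inequality gives
  $|\varrho(gg_1^{-1}) - \varrho(g)| \leq (e^{2d(g_1)}-1)\varrho(g)$,
  so $\varrho * \sigma$ lies between two positive multiples of
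  $\varrho$. We take $\nu_1$ to be the normalisation of
  $\varrho * \sigma * \sigma_{\pi/t_1} * \dotsb * \sigma_{\pi/t_J}$.
\end{proof}

Fix $\phi \in C^\infty(Y)$ with $\int \phi = 0$ and $\int \phi^2 = 1$.
Fix also a neighbourhood $\Omega$ of the identity such that
\begin{equation}\label{eq:Omega}
  \norm{g} < \frac32 \quad\text{and}\quad
  \int \phi(y)\phi(gy) \diff y \geq \frac12
  \qquad\text{for } g \in \Omega,
\end{equation}
and let $\rho = \nu(\Omega)/2 > 0$.

\begin{lemma}\label{lem:keys}
  Let $0 < \eta \leq \beta$ be sufficiently small. There are finitely
  many $g_l \in G$ and smooth functions
  $\omega_l \colon \torus \to [0,1]$, with disjoint supports and
  $\norm{\omega_l}_{C^r} \leq \eta^{-C}$, such that the following hold.
  \begin{enumerate}
    \item[(a)] All eight entries of $g_l$ have modulus in
      $[\beta^2,\beta^{-1}]$.
    \item[(b)] The set where no $\omega_l$ equals $1$ has measure
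      $O(\beta)$.
    \item[(c)] If $\supp\omega_l$ meets $(0,\rho)$, then
      $g_l \in \Omega$.
    \item[(d)] For all Lipschitz continuous $\varphi$ and all
      $y \in Y$,
      \[
        \sum_l \varphi(g_ly) \int \omega_l = \int_Y \varphi
        + O\bigl( \beta\norm{\varphi}_\infty
        + \eta\lipnorm{\varphi} \bigr).
      \]
  \end{enumerate}
\end{lemma}

\begin{proof}
  We have $\nu(\norm{g} > \beta^{-1}) = O(\beta)$. If
  $\norm{g} \leq \beta^{-1}$, then each column of $g$ has length at
  least $\beta$, and rotation invariance makes its direction uniformly
  distributed. Hence the elements satisfying (a) form a set of measure
  $1 - O(\beta)$.

  The Haar measure of $\{\norm{g} \leq 2\beta^{-1}\}$ is at most
  $\beta^{-C}$, so this set can be divided into $J \leq \eta^{-C}$
  pieces of diameter at most $\eta$, each inside or outside $\Omega$.
  List those inside $\Omega$ first, and choose $g_l$ in the $l$th
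  piece. Starting from $0$, lay out consecutive intervals in $\torus$
  whose lengths are the $\nu$-measures of the pieces. Let $\omega_l$ be
  a bump function supported in the interior of the $l$th interval and
  equal to $1$ on it except within $\eta/J$ of its ends. Put
  $\omega_l = 0$ if the interval is shorter than $3\eta/J$. Then
  (a)--(c) hold, and (d) follows from Lemma~\ref{lem:nu}.
\end{proof}

We turn to the base. A Markov partition for $f$ codes $\prob$ as a
mixing Markov chain \cite{Bowen}. Thus, if $E$ is determined by the
symbols up to some time and $E'$ by the symbols from $n$ steps later
onwards, then
\begin{equation}\label{eq:psi}
  \prob(E \cap E') = (1 + O(e^{-cn})) \prob(E) \prob(E').
\end{equation}
Let $\fcal_w$ be the partition determined by the symbols at times
$|t| \leq w$. Its atoms have diameter $O(2^{-w})$, and their boundaries
lie in $O(w)$ line segments of total length $O(e^w)$.

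\begin{lemma}\label{lem:decouple}
  Let $\tcal$ and $\tcal'$ be sets of at most $C$ integers at distance
  at least $n$ from each other. For every Lipschitz continuous $\Psi$,
  the integrals
  \[
    \int \Psi\bigl( (f^tx)_{t \in \tcal}, (f^tx)_{t \in \tcal'} \bigr)
    \diff x
    \quad\text{and}\quad
    \iint \Psi\bigl( (f^tx)_{t \in \tcal}, (f^tx')_{t \in \tcal'}
    \bigr) \diff x \diff x'
  \]
  differ by $O(e^{-cn}\lipnorm{\Psi})$.
\end{lemma}

\begin{proof}
  Replace each argument of $\Psi$ by a fixed point of its atom of
  $\fcal_{\lfloor n/3 \rfloor}$. Split $\tcal \cup \tcal'$ into maximal
  runs of successive elements from the same set. Different runs now use
  stretches of symbols at least $n/3$ apart. By \eqref{eq:psi}, both
  integrals are within the stated error of the integral in which all
  runs are independent.
\end{proof}

The loops of the cocycle will follow a fixed plane curve. Let
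$(U(t),V(t))$ be the unit speed path that comes from $(-\infty,0)$
along the horizontal axis, passes the origin at time $0$, turns at
\begin{gather*}
  (4,0),\ (4,3),\ (-5,3),\ (-5,4),\ (5,4),\ (5,-1), \\
  (0,-1),\ (0,1),\ (3,1),\ (3,2),\ (-6,2),\ (-6,5),
\end{gather*}
and leaves towards $(+\infty,5)$. Its twelve \emph{corners} are the
times $4$, $7$, $16$, $17$, $27$, $32$, $37$, $39$, $42$, $43$, $52$,
$55$. Its only double point is the origin, which it passes again at
time $38$. Put $\Xi = (\Xi_1,\Xi_2) = (U+V,U-V)$. Since the path runs
along the edges of the integer lattice,
\begin{equation}\label{eq:curve}
  \max_{i} |\Xi_i(t) - \Xi_i(s)|
  \geq \min\{1,\ t-s,\ |s| + |t-38|\}
\end{equation}
for $s < t$. Each $\Xi_i$ has slope $\pm1$, and slope $1$ for large
$|t|$. At each corner exactly one slope changes. A corner has
\emph{type} $(i,+)$ if $\Xi_i$ has a local maximum there and type
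$(i,-)$ if $\Xi_i$ has a local minimum. At the times
\begin{equation}\label{eq:keytimes}
  (b_1,\dotsc,b_6) = (2,15,31,41,50,67)
\end{equation}
the values of $\Xi$ are $(2,2)$, $(-1,-7)$, $(5,5)$, $(3,1)$, $(-2,-6)$
and $(11,1)$. Both coordinates therefore have the signs $+,-,+,+,-,+$
and modulus at least $1$ at these times.

The next lemma provides functions
$\chi_j^\iota \colon \torus^2 \to [0,1]$, where $j \geq 1$ and $\iota$
is one of the four types $(i,\pm)$ or a fifth type $\circ$. For a given
$x$ we use the following terms.
\begin{itemize}
  \item There is an \emph{event} of stage $j$ and type $\iota$ at time
    $m$ if $\chi_j^\iota(x_m) > 0$. It is \emph{complete} if
    $\chi_j^\iota(x_m) = 1$. Events of type $\circ$ are \emph{loops},
    and events of type $(i,\pm)$ are \emph{spurs} in component $i$.
  \item The \emph{core} and the \emph{buffer} of the event are the open
    real intervals with centre $m$ and radii $An_j$ and $100An_j$.
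  \item A spur has one \emph{pivot}, namely $m$, of its own type. A
    loop has twelve pivots $m + bn_j$, where $b$ is a corner, each with
    the type of its corner.
  \item $Z_j$ is the union of the cores of stage at most $j$. An
    integer is \emph{$j$-free} if it is not in $Z_j$.
\end{itemize}

\begin{lemma}\label{lem:events}
  There are smooth functions $\chi_j^\iota$, with $\chi_1^\circ = 0$
  and $\norm{\chi_j^\iota}_{C^r} \leq e^{Cn_j}$, such that the
  following hold for every $x$.
  \begin{enumerate}
    \item[(E1)] Distinct events of stage $j$ are more than $200An_j$
      apart.
    \item[(E2)] At each pivot of an event of stage $j \geq 2$ there is
      a complete spur of stage $j-1$ with the type of the pivot.
    \item[(E3)] The buffer of an event of stage $j$ at time $m$ meets
      $Z_{j-1}$ in a set of length at most $\delta n_j$. If $b$ is an
      integer, $|b| \leq A$, and $m + bn_j$ is not a pivot, then
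      $m + bn_j$ is $(j-1)$-free.
  \end{enumerate}
  Moreover, $\prob(0 < \chi_j^\iota < 1) \leq e^{-n_j}$ and
  $\prob(\chi_j^\iota > 0) \leq 5^{-j}/n_j$, and for all large $j$
  \begin{equation}\label{eq:loopmeasure}
    \prob(\chi_j^\circ = 1) \geq n_j^{-25/2}.
  \end{equation}
\end{lemma}

\begin{proof}
  We first work up to null sets and construct unions $V_j^\iota$ of
  atoms of $\fcal_{401An_j}$, visits to which play the role of events.
  Complete events are visits to $\tilde V_j^\iota$, the union of those
  atoms of $\fcal_{1000An_j}$ in $V_j^\iota$ that lie at distance at
  least $e^{-500An_j}$ from the boundaries of the atoms of
  $\fcal_{401An_j}$. The bounds on diameters and boundaries give
  $\prob(V_j^\iota \setminus \tilde V_j^\iota) \leq e^{-n_j}$. Write
  $V_j = \bigcup_\iota V_j^\iota$.

  Among the unions of atoms of $\fcal_K$, choose a set $V_0$ with
  measure in $[K^{-41},K^{-40}]$ and four disjoint sets $Q^\iota$, one
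  for each type of spur, with measures in $[1/(20K),1/(10K)]$. Put
  $V_0^\iota = V_0$. Together with (E1)--(E3) we prove by induction
  that, for spurs,
  \begin{equation}\label{eq:ratio}
    \frac{1}{160K} \leq
    \frac{\prob(V_j^\iota)}{\prob(V_{j-1}^\iota)} \leq \frac{1}{5K},
  \end{equation}
  with the lower bound replaced by $K^{-3}$ if $j = 1$. We also prove,
  for $j \geq 2$, that $\prob(V_j^\circ)$ is within a factor $C$ of the
  product of $\prob(V_{j-1}^\iota)$ over the types $\iota$ of the
  twelve corners. Since $K$ is large, these statements imply for all
  five types that
  \begin{equation}\label{eq:sparse}
    \prob(V_j^\iota) \leq K^{-40}(5K)^{-j}
    \quad\text{and}\quad
    \prob(\tilde V_j^\iota) \geq \tfrac12 \prob(V_j^\iota).
  \end{equation}

  For $j = 1$, let $V'$ consist of the points of $V_0$ that did not
  visit $V_0$ during the previous $200AK$ steps. By \eqref{eq:psi}, at
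  least half of $V_0$ has no visit to $V_0$ during $[-300AK,-3K]$. For
  such a point the first visit during $(-3K,0]$ is a visit to $V'$, so
  $\prob(V') \geq \prob(V_0)/(6K)$. The sets
  $V_1^\iota = V' \cap f^{-400AK}Q^\iota$ have the required properties.

  For $j \geq 2$ and a type of spur $\iota$, let
  $D^\iota = \tilde V_{j-1}^\iota \cap f^{-400An_j}Q^\iota$. Let
  $D^\circ$ be the set where (E2) holds for a loop at time $0$. Define
  $V_j^\iota$ as the set of $x \in D^\iota$ such that (E3) holds with
  $m = 0$ and the only visits to $V_{j-1}$ at times $|t| \leq 300An_j$
  are at the pivots. Two events of stage $j$ within $200An_j$ of each
  other then have the same pivots and hence coincide, which gives (E1).
  In view of \eqref{eq:psi}, it remains to show that
  $\prob(V_j^\iota) \geq \frac12\prob(D^\iota)$.

  Suppose that $x \in D^\iota$ visits $V_{j-1}$ at a time $t$ that is
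  not a pivot. By (E1), $t$ is more than $200An_{j-1}$ from each pivot.
  The orbit visits $V_{j-2}$ at time $t$ or $t + 4n_{j-1}$, and it
  visits the set of stage $j-2$ of the appropriate type at each pivot.
  These visits are determined by well separated stretches of symbols.
  By \eqref{eq:psi} and \eqref{eq:ratio}, the conditional probability
  given $D^\iota$ is at most $CK^{36}\prob(V_{j-2})$. The sum over
  $|t| \leq 300An_j$ is $O(K^{-2})$ by \eqref{eq:sparse}.

  Next, consider a point of the buffer at distance at least
  $2000An_{j-1}$ from the pivots. Given $D^\iota$, it belongs to
  $Z_{j-1}$ with probability at most
  $C\sum_{j'<j} n_{j'}\prob(V_{j'}) = O(K^{-40})$. The rest of the
  buffer has length $O(n_j/K)$. By Markov's inequality, (E3) fails with
  conditional probability $O(1/(\delta K))$. This completes the
  induction.

  By mollification we obtain $\chi_j^\iota$, equal to $1$ on
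  $\tilde V_j^\iota$ and supported in the interior of $V_j^\iota$, with
  the stated $C^r$ norm. The set of $x$ at which one of (E1)--(E3)
  fails is open and null, and hence empty. The measure estimates follow
  from those above, where for \eqref{eq:loopmeasure} we use
  $160^{12} < K^{1/2}$.
\end{proof}

By (E1) and (E3), the ends of a core of stage $j$ are $j$-free. Any two
cores are therefore nested or disjoint. We write $|\cdot|$ for length.

\begin{lemma}\label{lem:density}
  For every $x$ and all $s < t$, we have
  $|Z_j \cap [s,t]| \leq (t-s)/40 + 10An_j$.
\end{lemma}

\begin{proof}
  We claim that each point of $Z_j$ lies in a buffer $I$ of stage at
  most $j$ with $|Z_j \cap I| \leq |I|/80$. Every buffer of stage $j$
  has this property, by (E1) and (E3). A point of $Z_j$ outside these
  buffers belongs to $Z_{j-1}$. The buffer that induction provides for
  it has length at most $200An_{j-1}$, so it meets no core of stage
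  $j$. This proves the claim.

  Cover $Z_j \cap [s,t]$ by such buffers, and discard redundant ones so
  that no point is covered more than twice. Their lengths then add up
  to at most $2(t-s+400An_j)$.
\end{proof}

\section{Construction and Growth of \texorpdfstring{$B$}{B}}
\label{sec:props}
For each $j$, let $g_l$ and $\omega_l$ be given by
Lemma~\ref{lem:keys} with
\[
  \beta = e^{-\delta L_j} \quad\text{and}\quad \eta = e^{-\eps^2L_j}.
\]
We suppress their dependence on $j$. The \emph{key} of a loop of stage
$j$ at time $m$ is
\begin{equation}\label{eq:key}
  v_m = \sum_{e=1}^{k-1} \xi^{(1)}_{m + 38en_j/k} \in \torus.
\end{equation}
We call the $k-1$ times in this sum its \emph{reading times}. Since
positive powers of $f$ have positive entries, $v_m$ is a non-trivial
homomorphism of $\xi_m$, and so is uniformly distributed.

The cocycle will be the limit of cocycles $B_j = a(\Lambda)P_j$, where
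$P_0$ is the identity. To \emph{insert} a matrix at time $t$ means to
make it the value of $P_j(z_t)$. The \emph{size} of a change is the
norm of the difference $P_j - P_{j-1}$ that it causes.

Informally, a spur carries a rotation by almost $\pi/2$, and the angle
is closer to $\pi/2$ at each stage. A loop completes twelve such
rotations to exact right angles. Each of them reverses the direction of
motion in one component, so that the cocycle follows $\Xi$.

\begin{proposition}\label{prop:construction}
  There are smooth maps $P_j \colon \torus^4 \to G$ with
  $\norm{P_j} \leq 2$ and $\norm{P_1}_{C^r} \leq e^{\Lambda}$, and
  smooth functions $\psi_j \colon \torus^2 \to \reals^2$, such that the
  following hold.
  \begin{enumerate}
    \item[(B1)] $P_j(z_t) = P_{j-1}(z_t)$ unless $t$ lies in a core of
      stage $j$. In the core of a spur, only the component of the spur
      is changed.
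    \item[(B2)] If $s < t$ are $j$-free, then
      $B_j(s,t) = a(\ell_j(s,t))$, where
      \[
        \ell_j(s,t) = \Lambda(t-s)
        + \sum_{j' \leq j} \sum_{s < m < t} \psi_{j'}(x_m).
      \]
      Here $\psi_j(x_m) = 0$ unless there is an event of stage $j$ at
      time $m$, and $\norm{\psi_j}_{C^r} \leq e^{C_1L_j}$ with $C_1$
      depending only on $r$.
    \item[(B3)] The changes made at a stage $j \geq 2$ are of two
      kinds. \emph{Outer} changes have $C^r$ size at most $e^{-L_j}$.
      \emph{Inner} changes have $C^0$ size at most $2e^{-L_{j-1}}$ and
      $C^r$ size at most $e^{-L_{j-1}/2}$. Each inner change is made in
      the core and in the component of a spur of stage $j-1$ located at
      a pivot of stage $j$.
    \item[(B4)] Suppose that there is a complete loop of stage $j$ at
      time $m$ and that $\omega_l(v_m) = 1$. Then
      $B_j(m,m+38n_j) = g_l$. Moreover, for $s < t$ within $96An_j$ of
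      $m$,
      \[
        \log\norm{B_j(s,t)} \geq
        \Lambda \min\{n_j,\ t-s,\ |s-m| + |t-m-38n_j|\} - C\delta L_j.
      \]
  \end{enumerate}
\end{proposition}

Each step of $B_j$ has norm at most $e^{2\Lambda}$. Splitting $(s,t)$
into maximal cores and the intervals between them, we see from (B1) and
(B2) that in both components
\begin{equation}\label{eq:drift}
  |\ell_j(s,t) - \Lambda(t-s)| \leq 3\Lambda |Z_j \cap [s,t]|
  \qquad\text{for $j$-free } s < t.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:construction}]
  Let $\theta_0 = 0$ and $\theta_j = \arccos e^{-L_j}$ for $j \geq 1$.
  We add the following statement to the induction.
  \begin{enumerate}
    \item[(B5)] For a complete spur of stage $j$ and type $(i,\pm)$ at
      time $m$, the product over its core $(s,t)$ has, in component
      $i$, the form
      \[
        a(\cdot)\, u^-(\cdot)\, a(\cdot)\, R_{\pm\theta_j}\,
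        a(\cdot)\, u^+(\cdot)\, a(\cdot).
      \]
      The rotation is inserted at time $m$. The unipotent factors,
      called \emph{corrections}, are insertions of $C^r$ size at most
      $e^{-L_j}$. The diagonal factors are the products of the
      remaining matrices. Their exponents add up to $\ell_j(s,m)$ on
      the right of the rotation and to $\ell_j(m,t)$ on its left.
  \end{enumerate}

  Suppose that stage $j-1$ is finished, and consider an event of stage
  $j$, which we place at time $0$. By (E1), different events can be
  treated separately. Let $\chi$ be the function that defines the
  event. For $e = 1,2,3$, let $\zeta_e \in [0,1]$ be a fixed smooth
  function of $\chi(x)$ that is $0$ when $\chi \leq e/4$ and $1$ when
  $\chi \geq (e+1)/4$. Thus $\zeta_{e+1} > 0$ implies $\zeta_e = 1$.
  Nothing will be changed where $\chi \leq \frac14$, so the formulas
  below define smooth maps on $\torus^4$.

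  We begin with two estimates. Since $\Lambda$ is chosen last, any
  factor $e^{Cn_j}$ is at most $e^{\delta L_{j-1}}$. This covers the
  $C^r$ norms of the $\zeta_e$ and the cost of composing with $f^t$ for
  $|t| \leq Cn_j$. Secondly, let $s < t$ lie in the buffer, each being
  $(j-1)$-free or a pivot. Then
  \begin{equation}\label{eq:rods}
    |\ell_{j-1}(s,t) - \Lambda(t-s)| \leq 4\delta L_j
    \quad\text{and}\quad
    \norm{\ell_{j-1}(s,t)}_{C^r} \leq e^{\delta L_j}.
  \end{equation}
  The first bound follows from \eqref{eq:drift} and (E3), since by (B5)
  half a core at a pivot contributes an error of at most $3AL_{j-1}$.
  The second follows from (B2), as $K$ is large compared with
  $C_1/\delta$.

  \emph{Step 1: the inner changes.} Let $\theta_* = \theta_j$ for a
  spur and $\theta_* = \pi/2$ for a loop, and put
  \[
    \theta = \theta_{j-1} + \zeta_2(\theta_* - \theta_{j-1}).
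  \]
  If $j = 1$, insert $R_{\pm\theta}$ at the pivot, in the component and
  with the sign given by its type. If $j \geq 2$, each pivot carries a
  complete spur of stage $j-1$ by (E2). Multiply the parameters of its
  two corrections by $1-\zeta_1$, and replace its rotation by
  $R_{\pm\theta}$. Since $\pi/2 - \theta_{j-1} \leq 2e^{-L_{j-1}}$,
  these changes have the sizes required in (B3).

  Let us compute their effect. The product in (B5) is diagonal by (B2).
  So when the old corrections are moved through the diagonal factors to
  stand next to the rotation, they become $u^-(\pm\tan\theta_{j-1})$
  and $u^+(\mp\tan\theta_{j-1})$. After the change, the three middle
  factors therefore multiply to the matrix
  \[
    Q = \begin{pmatrix} \cos\theta & p \\ -p & q \end{pmatrix},
    \qquad p = \zeta_1\sin\theta,
  \]
  if the sign is $+$, and to its transpose $Q^\top$ if the sign is $-$.
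  Here either $\zeta_1 = 1$ and $q = \cos\theta$, or
  $\theta = \theta_{j-1}$ and $q = (1-p^2)/\cos\theta$.

  \emph{Step 2: the new corrections.} Let $N$ be the product over
  $(-70n_j,70n_j)$ after Step~1. We claim that in each component
  $N_{11} \geq e^{-200L_j}$. For a spur, $N$ is either diagonal or a
  single $Q$ or $Q^\top$ between diagonal matrices, and the claim
  follows from \eqref{eq:rods} and $\cos\theta \geq e^{-L_j}$. For a
  loop, the maxima and minima of $\Xi_i$ alternate. Thus $N$ is a
  product of positive diagonal matrices and matrices
  \[
    Q^\top a(\ell) Q = \begin{pmatrix}
      e^{\ell}\cos^2\theta + e^{-\ell}p^2
      & p(e^{\ell}\cos\theta - e^{-\ell}q) \\
      p(e^{\ell}\cos\theta - e^{-\ell}q)
      & e^{\ell}p^2 + e^{-\ell}q^2
    \end{pmatrix}
  \]
  with $\ell \geq L_j/2$. In both cases for $q$, these matrices have
  non-negative entries and upper left entry at least $e^{-\ell}$. Hence
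  $N_{11}$ is at least the product of the upper left entries of the
  factors, which proves the claim.

  Define $\psi_j(x) = \log N_{11} - \ell_{j-1}(-70n_j,70n_j)$. By the
  claim and \eqref{eq:rods}, the functions $\psi_j$, $N_{12}/N_{11}$
  and $N_{21}/N_{11}$ have $C^r$ norm at most $e^{C_1L_j}$, where $C_1$
  depends on $r$ but not on $A$. Put
  \[
    \ell_- = \ell_{j-1}(-(A-1)n_j,-70n_j), \qquad
    \ell_+ = \ell_{j-1}(70n_j,(A-1)n_j),
  \]
  and insert
  \[
    u^+\bigl( -e^{-2\ell_-}N_{12}/N_{11} \bigr)
    \quad\text{and}\quad
    u^-\bigl( -e^{-2\ell_+}N_{21}/N_{11} \bigr)
  \]
  at the times $-(A-1)n_j$ and $(A-1)n_j$, respectively. These times
  are $(j-1)$-free, so nothing was inserted there before. The identity
  \[
    u^-(-N_{21}/N_{11})\, N\, u^+(-N_{12}/N_{11}) = a(\log N_{11})
  \]
  shows that the product over the core is again diagonal, with its
  exponent increased by $\psi_j$. This gives (B2). The new corrections
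  have $C^r$ size at most $e^{(C_1+1-2(A-71))L_j}$, and we fix $A$ so
  that this is at most $e^{-L_j}$. For a complete spur the old
  corrections have been removed and $Q = R_{\theta_j}$, so (B5) holds
  at stage $j$.

  \emph{Step 3: the key.} This step concerns only loops with
  $\zeta_3 > 0$. For these, $Q = R_{\pi/2}$, the matrix $N$ is
  diagonal, and the new corrections are trivial. Let $h_t$ be the
  product over $(0,t)$ after Step~2, or the inverse of the product over
  $(t,0)$ if $t < 0$. Since $a(\ell)R_{\pi/2} = R_{\pi/2}a(-\ell)$,
  \eqref{eq:rods} gives
  \begin{equation}\label{eq:frames}
    h_t = w_t\, a(X_t), \qquad
    X_t = L_j\, \Xi(t/n_j) + O(\delta L_j)
  \end{equation}
  for all $(j-1)$-free $t$ in the buffer. Each component of $w_t$ is
  the identity or $R_{\pi/2}$, and $X_t$ is a signed sum of at most
  thirteen of the exponents in \eqref{eq:rods}.

  Suppose that $v_0 \in \supp\omega_l$; if there is no such $l$, we
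  change nothing. Let $E = h_{38n_j}^{-1}g_l$. Since $\Xi(38) = 0$,
  Lemma~\ref{lem:keys}(a) shows that all entries of $E$ have modulus
  $e^{O(\delta L_j)}$. Direct multiplication gives
  \[
    E = u^-\Bigl( \frac{E_{22}-1}{E_{12}} \Bigr)\, u^+(E_{12})\,
    u^-\Bigl( \frac{E_{11}-1}{E_{12}} \Bigr).
  \]
  Multiply the three parameters by $\zeta_3\omega_l(v_0)$, and call the
  resulting factors $\gamma_3,\gamma_2,\gamma_1$ from left to right.
  Put $\gamma_4 = \gamma_3^{-1}$, $\gamma_5 = \gamma_2^{-1}$ and
  $\gamma_6 = \gamma_1^{-1}$. With $b_e$ as in \eqref{eq:keytimes},
  insert $h_t\gamma_eh_t^{-1}$ at the $(j-1)$-free time $t = b_en_j$.
  This completes the definition of $P_j$. For $s < t$ in the buffer we
  now have
  \begin{equation}\label{eq:withkey}
    B_j(s,t) = h_t \Bigl( \prod_{s \leq b_en_j < t} \gamma_e \Bigr)
    h_s^{-1},
  \end{equation}
  with later factors on the left. As $\gamma_6 \dotsm \gamma_1$ is the
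  identity, (B2) is unaffected.

  Conjugation by $a(X)$ multiplies the parameter of $u^\pm$ by
  $e^{\pm2X}$. By \eqref{eq:frames} and the signs of $\Xi(b_e)$, each
  of the six parameters is therefore multiplied by a function of $C^r$
  norm at most $e^{-2L_j + C\delta L_j}$. The parameters in the
  factorisation of $E$ have $C^r$ norm at most $e^{C\delta L_j}$.
  Regarded as a function of the point at which the insertion is made,
  $\omega_l(v_0)$ has $C^r$ norm at most
  $\eta^{-C}e^{C\kappa n_j} \leq e^{C\eps L_j}$. Since $\eps$ is small,
  the six insertions have $C^r$ size at most $e^{-L_j}$. They and the
  new corrections are the outer changes. This proves (B1) and (B3).
  Each component of $P_j(z)$ is a rotation or a small unipotent, so
  $\norm{P_j} \leq 2$.

  \emph{Step 4: proof of \textup{(B4)}.} Here
  $\zeta_3\omega_l(v_0) = 1$, so \eqref{eq:withkey} gives
  $B_j(0,38n_j) = h_{38n_j}E = g_l$. For the lower bound, move $s$ and
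  $t$ outwards to $(j-1)$-free times. Each moves by at most
  $2An_{j-1}$, which changes both sides of the inequality by
  $O(\delta L_j)$. After cancellation, the middle product $\gamma$ in
  \eqref{eq:withkey} is a product of consecutive factors of
  $\gamma_3\gamma_2\gamma_1$ or the inverse of one. Its diagonal
  entries therefore belong to $\{1,E_{11},E_{22}\}$. Considering the
  diagonal entries of $a(X_t)\gamma a(-X_s)$, we obtain
  \[
    \log\norm{B_j(s,t)} \geq
    L_j \max_i |\Xi_i(t/n_j) - \Xi_i(s/n_j)| - C\delta L_j.
  \]
  The result now follows from \eqref{eq:curve}.
\end{proof}

By (B3), the maps $B_j$ converge in $C^r$. Let $B$ be their limit and
let $T$ be given by \eqref{eq:skew}. Both $T$ and $T^{-1}$ have
Lipschitz constant at most $e^{C\Lambda}$.

We now show that $B(s,t)$ is large unless $(s,t)$ is close to the
double point of a loop. Define
\[
  \Delta(s,t) = \inf \bigl( |s-m| + |t-m-38n_j| \bigr),
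\]
where the infimum is over all $j$ and $m$ for which there is a loop of
stage $j$ at time $m$. This quantity depends on $x$ but not on $\xi$.
Given $s < t$ with $t-s$ large, let $j$ be determined by
\[
  n_j/10 < t-s \leq n_{j+1}/10.
\]
We say that $z$ is \emph{good for $(s,t)$} if every loop of stage $j$
whose core meets $[s,t]$ is complete and its key satisfies
$\omega_l(v_m) = 1$ for some $l$.

\begin{proposition}\label{prop:growth}
  Let $t-s$ be sufficiently large. The points that are not good for
  $(s,t)$ have measure at most $e^{-\tau(t-s)}$. If $z$ is good for
  $(s,t)$, then
  \begin{equation}\label{eq:growth}
    \log\norm{B(s,t)} \geq
    \Lambda\min\{c(t-s),\ \Delta(s,t)\} - C\delta\Lambda(t-s).
  \end{equation}
  If in addition $\Delta(s,t) = 0$, then $\omega_l(v_s) = 1$ for some
  $l$, and
  \begin{equation}\label{eq:return}
    \dist(B(s,t),g_l) \leq e^{-L_j}.
  \end{equation}
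\end{proposition}

\begin{proof}
  By Lemmas~\ref{lem:keys}(b) and \ref{lem:events}, the points that are
  not good have measure at most
  $Cn_{j+1}(e^{-n_j} + e^{-\delta L_j})$. This proves the first claim.

  We next show that, for every $z$ and $j'$ and in each component,
  \begin{equation}\label{eq:long}
    \log\norm{B_{j'}(s,t)} \geq \Lambda(t-s)/2
    \qquad\text{if } t-s \geq 95An_{j'}.
  \end{equation}
  Move $s$ and $t$ outwards to $j'$-free times. This changes the
  logarithm of the norm by at most $8AL_{j'}$. Then \eqref{eq:drift}
  and Lemma~\ref{lem:density} give the lower bound
  $\frac{9}{10}\Lambda(t-s) - 38AL_{j'}$, and \eqref{eq:long} follows.

  Let $B^*$ be obtained from $B_j$ by making only the inner changes of
  stage $j+1$. By (B3), all remaining changes together have $C^0$ size
  at most $4e^{-L_{j+1}}$. Telescoping the products gives
  \begin{equation}\label{eq:truncate}
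    \norm{B(s,t) - B^*(s,t)}
    \leq 4(t-s)e^{2\Lambda(t-s)}e^{-L_{j+1}} \leq e^{-L_{j+1}/2}.
  \end{equation}
  It is therefore enough to prove \eqref{eq:growth} for $B^*$. Pivots
  of stage $j+1$ are at least $n_{j+1}$ apart, so $[s,t]$ meets at most
  one of the cores in which $B^*$ differs from $B_j$. Hence $B^*(s,t)$
  and $B_j(s,t)$ agree in at least one component. If
  $t-s \geq 95An_j$, we conclude by \eqref{eq:long}.

  Otherwise $[s,t]$ meets at most one core of stage $j$. If it meets
  none, or meets the core of a spur, then $B^*(s,t)$ agrees with
  $B_{j-1}(s,t)$ in one component. We again conclude by
  \eqref{eq:long}, because $n_j/10 \geq 95An_{j-1}$. If it meets the
  core of a loop, then $B^*(s,t) = B_j(s,t)$, and (B4) gives
  \eqref{eq:growth}.

  Finally, $\Delta(s,t) = 0$ means that there is a loop of stage $j$ at
  time $s$ and that $t = s + 38n_j$. Then $B^*(s,t) = g_l$ by (B4).
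  Since $\norm{g_l^{-1}} \leq 2e^{\delta L_j}$, \eqref{eq:return}
  follows from \eqref{eq:truncate}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:general}}
\label{sec:proof}
Let $\tcal$ be a set of at most $k$ integers, and for each
$t \in \tcal$ let $\varphi_t \colon M \to \reals$ satisfy
$\lipnorm{\varphi_t} \leq 1$. We first estimate the correlation with
$x$ held fixed,
\[
  \langle\tcal\rangle_x
  = \iint \prod_{t \in \tcal} \varphi_t(T^t(x,\xi,y))
  \diff y \diff\xi.
\]

\begin{proposition}\label{prop:split}
  Suppose that the diameter $n$ of $\tcal$ is sufficiently large. For
  every $x$ outside a set of measure $e^{-\tau n}$ there is a partition
  of $\tcal$ into at least two sets $\tcal_i$ such that
  \[
    \Bigl| \langle\tcal\rangle_x - \prod_i \langle\tcal_i\rangle_x
    \Bigr| \leq e^{-\tau n}.
  \]
\end{proposition}

\begin{proof}
  Call $z$ good if it is good for all pairs $s < t$ within distance $n$
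  of $\tcal$ with $t-s \geq \delta n$. By
  Proposition~\ref{prop:growth} and Fubini's theorem, we may discard an
  exponentially small set of $x$ and assume that $(x,\xi)$ is good for
  all but an exponentially small set of $\xi$. Fix such an $x$.

  \emph{Choice of scale.} Since $K > 1/\delta$, at most one $n_j$ lies
  in $[\delta n,n]$. List this number, if it exists, together with
  $t-s$ and $\Delta(s,t)$ for all $s < t$ in $\tcal$. The list has
  fewer than $k^2$ entries. Hence there is $w = \eps^{3q}n$, with
  $1 \leq q \leq k^2$, such that every entry is at most $w$ or at least
  $W = \eps^{-3}w$. Note that $\delta n \leq w$ and $W \leq n$. The
  relation $|t-s| \leq w$ partitions $\tcal$ into at least two clusters
  $\tcal_i$, at mutual distance at least $W$.

  Call two clusters \emph{linked} if $\Delta(s,t) \leq w$ for some $s$
  in the earlier one and $t$ in the later one. They then lie within
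  $2w$ of $m$ and $m + 38n_j$, respectively, for a loop of some stage
  $j$ at a time $m$. We have $w < n_j \leq n$, so $n_j$ is the number
  in our list and
  \begin{equation}\label{eq:scales}
    \delta n_j \leq w \leq \eps^3n_j.
  \end{equation}
  By (E1), each cluster is linked to at most one other.

  Assign a base time $t_i$ to each cluster. For a linked pair use $m$
  and $m + 38n_j$, and otherwise use any element of the cluster. The
  functions
  \[
    \Phi_i = \prod_{t \in \tcal_i} \varphi_t \circ T^{t-t_i}
  \]
  satisfy $|\Phi_i| \leq 1$ and $\lipnorm{\Phi_i} \leq e^{C\Lambda w}$.
  Write $\bar\Phi_i(z) = \int \Phi_i(z,y) \diff y$.

  \emph{Integration in $y$.} Let $z$ be good. If $t_i < t_{i'}$ are the
  base times of clusters that are not linked to each other, then
  $t_{i'} - t_i$ and $\Delta(t_i,t_{i'})$ are at least $W/2$. Since
  $\delta n \leq \eps^3W$, \eqref{eq:growth} gives
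  $\norm{B(t_i,t_{i'})} \geq e^{c\Lambda W}$.

  For a linked pair, use \eqref{eq:return} to replace $B(t_i,t_{i'})$
  by $g_l$, and regard
  $y \mapsto \Phi_i(z_{t_i},y)\Phi_{i'}(z_{t_{i'}},g_ly)$ as a single
  function. By Lemma~\ref{lem:keys}(a) and \eqref{eq:scales}, its
  Lipschitz norm is at most $e^{C\Lambda w}$. Theorem~\ref{thm:beg} now
  applies, with error $e^{C\Lambda w - c\Lambda W}$. It shows that the
  integral in $y$ is exponentially close to the product of
  $\bar\Phi_i(z_{t_i})$ over the clusters without a link and of
  \begin{equation}\label{eq:pair}
    \sum_l \omega_l(v_{t_i})
    \int \Phi_i(z_{t_i},y)\, \Phi_{i'}(z_{t_{i'}},g_ly) \diff y
  \end{equation}
  over the linked pairs. This product is defined and bounded by $1$ for
  every $\xi$. Its integral in $\xi$ is therefore exponentially close
  to $\langle\tcal\rangle_x$.

  \emph{Removal of the links.} Suppose that there are linked pairs. The
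  product is a function of the points $\xi_t$ at the base times and the
  reading times, with Lipschitz norm at most $e^{C\eps^2L_j}$.

  Consider one linked pair. Its $k-1$ reading times are at least
  $38n_j/k$ from each other and from its two base times, and there are
  at most $k-2$ other base times. One reading time is therefore at
  distance at least $n_j/k$ from all base times. By (E1) it is also far
  from the reading times of other loops. By Lemma~\ref{lem:decouple},
  we may replace $\xi_t$ at that time by an independent uniform point,
  with an error of at most
  \[
    e^{C\eps^2L_j - c\kappa n_j} = e^{(C\eps^2 - c\eps)L_j}.
  \]
  The key is now uniform and independent of all other variables in the
  product. By Lemma~\ref{lem:keys}(d), integrating it turns
  \eqref{eq:pair} into
  \[
    \bar\Phi_i(z_{t_i})\bar\Phi_{i'}(z_{t_{i'}})
    + O\bigl( e^{-\delta L_j} + e^{-\eps^2L_j + C\Lambda w} \bigr).
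  \]
  Both errors are exponentially small in $n$, by \eqref{eq:scales} and
  $n_j \geq \delta n$. We repeat this for each linked pair.

  We are left with $\int \prod_i \bar\Phi_i(z_{t_i}) \diff\xi$. By
  Lemma~\ref{lem:decouple}, it differs from the product of the
  integrals by at most $e^{C\Lambda w - c\eps\Lambda W}$, which is
  exponentially small. Finally,
  $\int \bar\Phi_i(z_{t_i}) \diff\xi = \langle\tcal_i\rangle_x$, since
  $B(0,t_i)$ preserves $\diff y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
  For (i), let $\tcal$ consist of $k$ times with smallest gap $n$,
  which we may assume to be large. Discard the exceptional sets of
  Proposition~\ref{prop:split} for all subsets of $\tcal$ with at least
  two elements. For the remaining $x$, repeated use of the proposition
  shows that $\langle\tcal\rangle_x$ is within $e^{-\tau n}$ of
  \[
    \prod_{t \in \tcal} \iint \varphi_t(f^tx,\xi,y) \diff y \diff\xi.
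  \]
  We integrate in $x$ and apply Lemma~\ref{lem:decouple} once more.

  For (ii), choose a non-zero smooth function $\omega \geq 0$ supported
  in $(0,\rho/k)$. Let $\varphi_0 = \varphi_k = \phi(y)$ and
  $\varphi_i = \omega(\xi^{(1)})$ for $0 < i < k$. Let $j$ be large and
  $n = 38n_j/k$. The correlation in (ii) is
  \[
    \int \prod_{i=1}^{k-1} \omega(\xi^{(1)}_{in})
    \Bigl( \int \phi(y)\phi(B(0,kn)y) \diff y \Bigr) \diff z.
  \]
  Points that are not good for $(0,kn)$ contribute an exponentially
  small amount. We divide the $x$-torus into three sets according to
  the value of $\Delta = \Delta(0,kn)$.

  Where $\Delta \geq \eps^3n_j$, \eqref{eq:growth} gives
  $\log\norm{B(0,kn)} \geq \eps^3L_j/2$ at good points. The
  contribution is exponentially small by Theorem~\ref{thm:beg}.

  Where $0 < \Delta < \eps^3n_j$, there is a loop of stage $j$ at a
  time $m$ with $0 < |m| < \eps^3n_j$. Fix such an $x$. By
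  \eqref{eq:return}, applied to $(m,m+kn)$, we may replace the inner
  integral by \eqref{eq:pair}, with base times $m$ and $m+kn$ and with
  both functions equal to $\varphi_0 \circ T^{-m}$. The points that are
  not good for one of these pairs again have exponentially small
  measure. The function $\varphi_0 \circ T^{-m}$ has mean zero on every
  fibre and Lipschitz norm at most $e^{C\eps^3L_j}$.

  As in the previous proof, Lemma~\ref{lem:decouple} makes the pair
  $(\xi_n,\xi_{n+m})$ independent of the other variables, up to an
  exponentially small error. The off-diagonal entries of $f^{\kappa m}$
  are non-zero, so $(\xi_n^{(1)},\xi_{n+m}^{(1)})$ is uniformly
  distributed on $\torus^2$. The variable $\xi_{n+m}^{(1)}$ appears
  only in the key. Integrating it first and using
  Lemma~\ref{lem:keys}(d), we find that this contribution is also
  exponentially small.

  Where $\Delta = 0$, there is a loop of stage $j$ at time $0$, and its
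  reading times are exactly $n,2n,\dotsc,(k-1)n$. If
  $\prod_i \omega(\xi^{(1)}_{in}) \neq 0$, then $v_0 \in (0,\rho)$. At
  good points the inner integral is then at least $\frac13$, by
  \eqref{eq:return}, Lemma~\ref{lem:keys}(c) and \eqref{eq:Omega}. By
  Lemma~\ref{lem:decouple}, the integral of
  $\prod_i \omega(\xi^{(1)}_{in})$ tends to $(\int\omega)^{k-1}$.
  Together with \eqref{eq:loopmeasure}, this shows that the whole
  correlation is at least
  \[
    cn_j^{-25/2} - e^{-\tau n} \geq n^{-13}
  \]
  for all large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We may assume that $r \geq 2$. Take $M = \torus^4 \times Y$ and the
  map of Theorem~\ref{thm:general}. Choosing all but two observables in
  (i) to be constant shows that it is exponentially mixing. It is
  therefore Bernoulli by \cite{DKR}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ld}]
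  Let $B'$ be the first component of $B$, and let $n = 95An_j$. The
  interval $[0,n]$ meets a core of stage $j+1$ with probability
  $O(5^{-j})$. When it does not, \eqref{eq:long} and
  \eqref{eq:truncate} give $\log\norm{B'(0,n)} \geq \Lambda n/2 - 1$.
  The Lyapunov exponent is thus at least $\Lambda/2$.

  Now let $n = 38n_j$. By \eqref{eq:loopmeasure}, the points that are
  good for $(0,n)$, have a loop of stage $j$ at time $0$, and satisfy
  $v_0 \in (0,\rho)$ have measure at least $n^{-13}$ when $j$ is large.
  For these points $\norm{B'(0,n)} \leq 2$, by \eqref{eq:return},
  Lemma~\ref{lem:keys}(c) and \eqref{eq:Omega}.
\end{proof}

\section{Final Remarks}\label{sec:final}

\subsection{}
Riemannian volume satisfies the assumptions on balls, annuli and
packing numbers made in \cite{RS}. The case $k = 2$ of
Theorem~\ref{thm:main} therefore shows that these assumptions, together
with exponential decay of $2$-fold correlations and any finite
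smoothness, do not imply the $3$-fold hypothesis of that paper. We do
not claim that the conclusions of \cite{RS, PRS} fail for our maps, and
the construction says nothing about Lozi maps in particular.

\subsection{}
The choice of lattice matters in Lemma~\ref{lem:nu}. If some
non-constant joint eigenfunction had both eigenvalues at most
$\frac14$, its spherical function would be positive, and no
bi-invariant probability measure could annihilate it. The conclusion of
Lemma~\ref{lem:eigen} is thus necessary as well as sufficient for $\nu$
to exist.

\subsection{}
We have not settled the question of \cite{DKR} for $C^\infty$
diffeomorphisms. The inner changes of stage $j$ have amplitude about
$e^{-\Lambda n_j/K}$ and are cut off at scale $e^{-Cn_j}$, so $\Lambda$
has to grow with $r$. Nor do we expect the exponent $13$ to be optimal.
It arises because each of the twelve corners of $\Xi$ costs slightly
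more than a factor $n^{-1}$. We do not know whether, for smooth
measures, exponential decay at one order forces any rate at the next.

\end{document}
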